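\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\I}{{\bf 1}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\dint}{{\rm d}}
\newcommand{\ee}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\BV}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}

\numberwithin{equation}{section}

\begin{document}
\title{Central limit theorems for maximum weight matchings}
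\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Give the edges of a finite graph of bounded degree independent random weights, for instance exponential, uniform or Gaussian ones, and consider the matching of maximum total weight. We show that this matching has exponential decay of correlations, derive expectation and variance asymptotics for its weight, and prove a central limit theorem with the optimal rate of convergence. Apart from the degree bound, nothing is assumed about the graph: it may have many short cycles and exponential volume growth.
\end{abstract}

\section{Introduction and results}

The maximum weight matching of a graph with random edge weights is a basic model of probabilistic combinatorial optimization, cf.\ \cite{AS,GNS}. In statistical physics it is known as the ground state of the disordered monomer-dimer model. A local change of the weights alters the optimal matching along an alternating path, and limit theorems for the model depend on knowing how far this path reaches.

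To define the model, let $G=(V,E)$ be a finite simple graph with $n=|E|\geq1$ edges, all of whose degrees are at most $D\geq2$. Let $w=(w_e)_{e\in E}$ be independent random weights with a common law $\nu$ that has a Lebesgue density $f$. We assume throughout that $\nu((0,\infty))>0$ and that, for some $L\in[1,\infty)$,
\begin{equation}\label{eq:Assumption}
f(s)\leq L\qquad\text{and}\qquad \nu((s,\infty))\leq L f(s)\,,\qquad s>0\,.
\end{equation}
Every log-concave density with $f(0+)>0$ satisfies \eqref{eq:Assumption}, since it is bounded and has a non-decreasing hazard rate. This includes the exponential laws, the uniform law on $[0,1]$ and all Gaussian laws. A matching is a possibly empty set of pairwise disjoint edges. For a subgraph $H$ of $G$ we put
$$
F(H):=\max\Big\{\sum_{e\in M}w_e: M\text{ is a matching of }H\Big\}
$$
and denote by $M(H)$ the almost surely unique maximizer.

The model is well understood on graphs that look locally like trees. Laws of large numbers were obtained by Aldous and Steele \cite{AS} for random trees and by Gamarnik, Nowicki and Swirszcz \cite{GNS} for sparse random graphs with exponential weights; general continuous weights are treated in \cite{ELMP}. Cao \cite{Cao} proved a central limit theorem on sparse Erd\H{o}s--R\'enyi graphs with exponential weights, see also \cite{SW}. On general graphs the theory is mostly restricted to positive temperature, where there is no phase transition \cite{HL,vdB} and where Lam and Sen \cite{LS1} proved a central limit theorem for the free energy under a growth condition. The two works closest to ours concern the ground state itself. Krishnan and Ray \cite{KR} proved its uniqueness for the disordered monomer-dimer model on $\mathbb Z^d$ and deduced a central limit theorem on tori, without a rate of convergence. For exponential weights, Lam and Sen \cite{LS2} established exponential decay of correlations on locally tree-like graphs and polynomial decay on graphs of maximum degree three. As far as we know, it has remained open whether correlations decay, and whether $F(G)$ is asymptotically Gaussian, on arbitrary graphs of bounded degree, even for exponential weights. We answer both questions for all laws satisfying \eqref{eq:Assumption}.

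Our first result says that the optimal matching is determined locally. We write $G-z$ for the graph obtained by deleting the vertex $z$, and $\sd$ for the symmetric difference. The subgraph induced by the vertices within distance $R$ of an endpoint of the edge $e$ is denoted by $G[e,R]$.

\begin{theorem}\label{thm:Decay}
There are constants $c,C\in(0,\infty)$ only depending on $D$ and $\nu$ such that the following holds for all $R\in\N$.
\begin{itemize}
\item[\rm(a)] For every vertex $z$, the set $M(G)\sd M(G-z)$ has expected size at most $C$, and it meets a vertex at distance at least $R$ from $z$ with probability at most $C\ee^{-cR}$.
\item[\rm(b)] For every edge $e$,
$$
\BP\big(e\in M(G)\sd M(G[e,R])\big)\leq C\ee^{-cR}\,.
$$
\end{itemize}
\end{theorem}

In particular, on any infinite graph of bounded degree the optimal matchings along an exhaustion by finite subgraphs converge edge by edge in probability, and the limit does not depend on the exhaustion.

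Next we consider the first two moments. A sequence of finite graphs converges locally in the sense of \cite{BS} if, for every $R$, the isomorphism class of the rooted ball of radius $R$ around a uniformly chosen vertex converges in distribution.

\begin{theorem}\label{thm:Variance}
There are constants $c,C\in(0,\infty)$ only depending on $D$ and $\nu$ such that
\begin{equation}\label{eq:VarianceOrder}
c\,n\leq\BV[F(G)]\leq C\,n\,.
\end{equation}
If the graphs $G_k=(V_k,E_k)$ have degrees at most $D$ and converge locally, then
$$
\lim_{k\to\infty}\frac{\BE[F(G_k)]}{|V_k|}\qquad\text{and}\qquad\lim_{k\to\infty}\frac{\BV[F(G_k)]}{|V_k|}
$$
exist and only depend on $\nu$ and the local limit. The second limit is positive whenever $\lim_k|E_k|/|V_k|>0$.
\end{theorem}

Our main result is a Berry--Esseen bound that is uniform in the graph.

\begin{theorem}\label{thm:CLT}
Let $Z$ be a standard Gaussian random variable. There is a constant $C\in(0,\infty)$ only depending on $D$ and $\nu$ such that
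$$
\sup_{s\in\R}\Big|\BP\Big(\frac{F(G)-\BE[F(G)]}{\sqrt{\BV[F(G)]}}\leq s\Big)-\BP(Z\leq s)\Big|\leq C\,n^{-1/2}\,.
$$
\end{theorem}

If $G$ consists of $n$ disjoint edges and the weights are exponential, then $F(G)$ has a Gamma distribution and the left-hand side is of exact order $n^{-1/2}$. Hence the rate is in general optimal.

Our results do not cover perfect matchings or unbounded degrees. A stronger form of correlation decay, in which the boundary condition may be chosen after the weights have been revealed, is obtained here only for bipartite graphs, see Remark \ref{rem:Bipartite}.

\medskip

We follow the strategy by which Schulte and Th\"ale \cite{ST} proved the central limit theorem for the radial spanning tree. One controls the difference operators of first and second order, obtains the variance asymptotics from a local model and their non-degeneracy from a local event, and concludes with a second-order Poincar\'e inequality \cite{LPS}. For the radial spanning tree, a long-range interaction forces a large region to be empty. No such criterion is available for matchings. Our substitute is an inequality for the alternating path $\Gamma=M(G)\sd M(G-z)$. It states that, unless an unusually large weight lies near the vertex $a$,
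$$
\BP(\Gamma\text{ visits }a)\leq C\,\BP(\Gamma\text{ ends next to }a)\,.
$$
Since $\Gamma$ has only one end besides $z$, the right-hand side is summable in $a$, whatever the graph. Paths of disagreement go back to van den Berg \cite{vdB}. Local modifications of the weights are a standard device, cf.\ \cite{AG,KR}, and the summation is similar in spirit to Wegner's estimate \cite{Wegner}.

On graphs of exponential growth this argument controls little more than the first moment of the length of $\Gamma$, which is not enough to get the optimal rate from the bounds in \cite{LPS,LRP}. We therefore combine Chatterjee's covariance formula \cite{Chatterjee} with Tikhomirov's differential equation for the characteristic function \cite{Tikhomirov}. In this form only first moments of the second-order differences are needed. Section \ref{sec:Preliminaries} collects background material, and the three theorems are proved in Sections \ref{sec:Decay}, \ref{sec:Variance} and \ref{sec:CLT}.

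\section{Preliminaries}\label{sec:Preliminaries}

\paragraph{Notation.} The letters $c,C$ stand for positive finite constants that only depend on $D$ and $\nu$ and may change from line to line. We write $x^+=\max\{x,0\}$, and $|I|$ for the length of an interval $I$. The set of neighbours of a vertex $a$ is $N(a)$, and $N[a]=N(a)\cup\{a\}$. Deletion of a vertex, an edge or a set of these is denoted by a minus sign. Paths are self-avoiding, and $|\gamma|$ is the number of vertices of a path $\gamma$.

The second inequality in \eqref{eq:Assumption} implies that $\nu((s,\infty))\leq\ee^{-s/L}$ for $s>0$, whence
\begin{equation}\label{eq:ExpMoment}
\BE[\exp(w_e^+/(2L))]\leq2\,.
\end{equation}
Outside a Lebesgue null set of weight vectors, different sets of edges have different total weights. We tacitly work outside this null set. Then every $M(H)$ is unique and consists of edges of positive weight.

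\paragraph{Removal costs and thresholds.} For a vertex $v$ of a subgraph $H$ let
$$
r_H(v):=F(H)-F(H-v)\,.
$$
This number is non-negative. It vanishes if $M(H)$ does not cover $v$, and otherwise it is at most the weight of the edge covering $v$. Distinguishing the possible partners of a vertex $a$, we see that
\begin{equation}\label{eq:Recursion}
F(H)=F(H-a)+\max_{u}\big(w_{au}-r_{H-a}(u)\big)^+\,,
\end{equation}
where $u$ runs through the neighbours of $a$ in $H$. We call $w_{au}-r_{H-a}(u)$ the \emph{offer} of $u$ to $a$. If all offers are negative, then $a$ is not covered by $M(H)$. Otherwise $M(H)=M(H-a-u)\cup\{au\}$ for the neighbour $u$ with the largest offer.

The \emph{threshold} of an edge $e=uv$ of $H$ is
\begin{equation}\label{eq:Threshold}
t_H(e):=F(H-e)-F(H-u-v)=r_{H-e}(u)+r_{H-u}(v)\geq0\,.
\end{equation}
It does not depend on $w_e$. We have $e\in M(H)$ if and only if $w_e>t_H(e)$, and
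\begin{equation}\label{eq:EdgeFormula}
F(H)=F(H-e)+(w_e-t_H(e))^+\,.
\end{equation}
For a vertex $z\notin e$ let $I_e$ be the open interval between $t_H(e)$ and $t_{H-z}(e)$. Then
\begin{equation}\label{eq:EdgeOnPath}
e\in M(H)\sd M(H-z)\quad\Longleftrightarrow\quad w_e\in I_e\,.
\end{equation}
Moreover, by \eqref{eq:EdgeFormula}, changing the weight of $e$ from $x$ to $x'>x$ changes $r_H(z)$ in absolute value by
\begin{equation}\label{eq:ChangeOfr}
|I_e\cap(x,x')|\,.
\end{equation}

We also need the following form of the usual exchange argument.

\begin{lemma}\label{lem:Exchange}
Let $z$ be a vertex of a subgraph $H$.
\begin{itemize}
\item[\rm(a)] $M(H)\sd M(H-z)$ is empty or a path with endpoint $z$.
\item[\rm(b)] Let $\{H_1,H_2\}=\{H,H-z\}$ and let $b\neq z$ be a vertex with $r_{H_1}(b)>r_{H_2}(b)$. Then $M(H_1)\sd M(H_2-b)$ is a path with endpoints $z$ and $b$.
\end{itemize}
\end{lemma}

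\begin{proof}
The components of the symmetric difference of two matchings $A$ and $B$ are paths and cycles. If $P$ is a component, then $A\sd P$ and $B\sd P$ are matchings whose weights have the same sum as those of $A$ and $B$. In (a), a component avoiding $z$ would thus produce a second maximizer. Since $z$ is covered by at most one of the two matchings, (a) follows.

In (b), let $A=M(H_1)$ and $B=M(H_2-b)$. As before, every component contains $z$ or $b$, and each of these two vertices is covered by at most one of $A$ and $B$. Let $P$ be the component containing $b$, with $P=\emptyset$ if $A$ does not cover $b$. If $P$ avoids $z$, then $A\sd P$ is a matching of $H_1-b$ and $B\sd P$ is a matching of $H_2$. This gives
$$
F(H_1-b)+F(H_2)\geq F(H_1)+F(H_2-b)\,,
$$
contrary to the assumption. Hence $P$ joins $b$ to $z$ and is the only component.
\end{proof}

\paragraph{Difference operators.} Let $\omega=(\omega_1,\ldots,\omega_n)$ have independent coordinates and let $\omega'$ be an independent copy. For $A\subset[n]:=\{1,\ldots,n\}$, let $\omega^A$ arise from $\omega$ by replacing $\omega_j$ with $\omega_j'$ for all $j\in A$. For a function $h$ and $j\notin A$ put
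$$
\Delta_jh(\omega^A):=h(\omega^A)-h(\omega^{A\cup\{j\}})\,.
$$
The next identity is a version of Lemma 2.3 in \cite{Chatterjee}. For complex-valued variables we write $\Cov(X,Y)=\BE[XY]-\BE[X]\BE[Y]$.

\begin{proposition}\label{prop:Covariance}
If $g(\omega)$ and $h(\omega)$ are square-integrable, then
$$
\Cov(g(\omega),h(\omega))=\frac12\sum_{j=1}^n\BE\big[\Delta_jg(\omega)\,\Delta_jh(\omega^{[j-1]})\big]\,.
$$
\end{proposition}

\begin{proof}
The covariance equals $\BE[g(\omega)(h(\omega)-h(\omega'))]=\sum_j\BE[g(\omega)\Delta_jh(\omega^{[j-1]})]$. Interchanging $\omega_j$ and $\omega_j'$ turns the $j$th summand into $-\BE[g(\omega^{\{j\}})\Delta_jh(\omega^{[j-1]})]$. It remains to average the two expressions.
\end{proof}

We identify $E$ with $[n]$ and write $F(w)$ for $F(G)$ as a function of the weights. If $w'$ is an independent copy of $w$, then \eqref{eq:EdgeFormula} shows that
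\begin{equation}\label{eq:FirstOrder}
|\Delta_jF(w^A)|\leq d_j:=|w_j^+-(w_j')^+|\,,\qquad j\notin A\,.
\end{equation}
By \eqref{eq:ExpMoment}, all moments of $d_j$ are finite.

\section{Proof of Theorem \ref{thm:Decay}}\label{sec:Decay}

Fix a vertex $z$ and let $\cF_z$ be the $\sigma$-field generated by the weights of the edges at $z$. Let $\Gamma$ be the path $M(G)\sd M(G-z)$, which we regard as the single vertex $z$ if it has no edges. We denote by $y$ the last vertex of $\Gamma$, seen from $z$, and by $\rad(\Gamma)$ the largest distance from $z$ to a vertex of $\Gamma$. A vertex $v\neq z$ is covered by exactly one of $M(G)$ and $M(G-z)$ if and only if $v=y$.

We first choose some constants. Put $\lambda:=4\log(2D)$ and define $\delta>0$ by
$$
\big(1+\delta\ee^{2\lambda(D+1)}\big)^{D(D+1)}=2\,.
$$
Choose $q>0$ with $0<\nu((q,\infty))\leq\delta$, and then $\kappa>0$ with $\nu((q+2\kappa,\infty))>0$. By \eqref{eq:Assumption} there is a constant $f_0>0$ such that
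\begin{equation}\label{eq:DensityBounds}
f_0\leq f(s)\leq L\,,\qquad 0<s\leq q+2\kappa\,.
\end{equation}
An edge $e$ is called \emph{heavy} if $z\notin e$ and $w_e>q$. A vertex $a$ is \emph{good} if no heavy edge has an endpoint in $N[a]$. Let $g(\gamma)$ be the number of good vertices on a path $\gamma$, and put
$$
\Xi:=\max_\gamma\Big(\frac{|\gamma|}2-g(\gamma)\Big)^+\,,\qquad
\Xi':=\max_\gamma\Big(\sum_{e\in\gamma,\,z\notin e}w_e^+-2L\lambda|\gamma|\Big)^+\,,
$$
where the maxima extend over all paths starting at $z$. Both variables are independent of $\cF_z$.

\begin{lemma}\label{lem:Peierls}
We have $\BE[\ee^{\lambda\Xi}]\leq2$ and $\BE[\ee^{\Xi'/(2L)}]\leq2$.
\end{lemma}

\begin{proof}
At most $D^m$ paths with $m$ vertices start at $z$. For such a path $\gamma$, the value of $g(\gamma)$ depends on at most $mD(D+1)$ edges, and one heavy edge prevents at most $2(D+1)$ vertices from being good. By the choice of $\delta$ we get $\BE[\ee^{\lambda(m-g(\gamma))}]\leq2^m$. Consequently,
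$$
\BE[\ee^{\lambda\Xi}]\leq1+\sum_{m\geq1}(2D)^m\ee^{-\lambda m/2}\leq2\,.
$$
In the same way, \eqref{eq:ExpMoment} yields $\BE[\ee^{\Xi'/(2L)}]\leq1+\sum_{m\geq1}(2D)^m\ee^{-\lambda m}\leq2$.
\end{proof}

The next lemma is the main step of the paper.

\begin{lemma}\label{lem:Local}
Let $a$ be a vertex with $\dist(z,a)\geq3$, and let $\cG_a$ be the $\sigma$-field generated by the weights of the edges without an endpoint in $N[a]$. Then, almost surely,
$$
\BP(a\in\Gamma,\ a\text{ is good}\mid\cG_a)\leq C\,\BP(y\in N[a]\mid\cG_a)\,.
$$
\end{lemma}

\begin{proof}
No edge with an endpoint in $N[a]$ contains $z$. Let $\bar w$ be the vector of the weights of $G-a$, and put
$$
\pi(\bar w):=\BP(y\in N[a]\mid\bar w)\,.
$$
For $b\in N(a)$ let $J_b=J_b(\bar w)$ be the open interval between $r_{G-a}(b)$ and $r_{G-a-z}(b)$. Let $\Lambda$ be the event that all edges of $G-a$ with an endpoint in $N(a)$ have weight at most $q$. It only depends on $\bar w$, it occurs if $a$ is good, and on $\Lambda$ we have $J_b\subset(0,q)$.

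\medskip
\noindent\textit{Step 1: Reduction to the intervals $J_b$.} The vertex $a$ lies on $\Gamma$ if and only if it accepts different offers in $G$ and in $G-z$, where staying uncovered counts as an offer of size zero. Pass from $(r_{G-a}(u))_{u\in N(a)}$ to $(r_{G-a-z}(u))_{u\in N(a)}$ by changing one coordinate at a time. When the coordinate $b$ is changed, the accepted offer can switch only if $w_{ab}\in m+J_b$, where $m\geq0$ is the best competing offer. Since $m$ does not depend on $w_{ab}$ and $f\leq L$ on $(0,\infty)$, we obtain
$$
\BP(a\in\Gamma,\ a\text{ is good}\mid\bar w)\leq L\,\I_\Lambda\sum_{b\in N(a)}|J_b|\,.
$$
It therefore suffices to show that, for fixed $b\in N(a)$,
\begin{equation}\label{eq:LocalGoal}
\BE[\I_\Lambda|J_b|\mid\cG_a]\leq C\,\BE[\pi(\bar w)\mid\cG_a]\,.
\end{equation}

Suppose that $\Lambda$ occurs and that $|J_b|>0$. Label the graphs $G-a$ and $G-a-z$ as $H_1$ and $H_2$ in such a way that $r_{H_1}(b)>r_{H_2}(b)$. Let $G_i\in\{G,G-z\}$ be the graph with $G_i-a=H_i$, and put
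$$
A:=M(H_1)\,,\qquad B:=M(H_2-b)\,,\qquad U:=N(a)\setminus\{b\}\,.
$$
By Lemma \ref{lem:Exchange} (b), $A\sd B$ is a path from $z$ to $b$. Hence every vertex of $U$ is covered either by both of $A$ and $B$ or by neither. We treat two cases, which are determined by $\bar w$.

\medskip
\noindent\textit{Step 2: Some $u\in U$ is covered by neither $A$ nor $B$.} In this case $r_{H_1}(u)=0$. Assume that the weights at $a$ satisfy
$$
w_{au}\in(\kappa/2,\kappa)\,,\qquad w_{ab}\in w_{au}+J_b\,,\qquad w_{au'}\in(0,\kappa/2)\ \text{ for }u'\in U\setminus\{u\}\,.
$$
By \eqref{eq:DensityBounds}, this has conditional probability at least $c|J_b|$ given $\bar w$. In $G_1$ the offer of $u$ equals $w_{au}>0$ and exceeds all other offers, so that $M(G_1)$ covers $u$. In $G_2$ the offer of $b$ exceeds $w_{au}$ and hence all other offers. Thus $M(G_2)=B\cup\{ab\}$, which does not cover $u$. It follows that $y=u$, and we have shown that
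\begin{equation}\label{eq:CaseOne}
\pi(\bar w)\geq c\,|J_b(\bar w)|\,.
\end{equation}

\medskip
\noindent\textit{Step 3: All vertices of $U$ are covered by both $A$ and $B$.} Let $\Phi$ be the set of edges of $A\cup B$ with an endpoint in $U$. Increase the weight of each $e\in\Phi$ by $\kappa|e\cap U|$. We denote the new vector by $\bar w^*$ and mark all quantities computed from it with a star. A matching gains at most $\kappa$ for each vertex of $U$ that it covers, whereas $A$ and $B$ gain exactly $\kappa|U|$. Therefore
$$
F^*(H_1)=F(H_1)+\kappa|U|\,,\qquad F^*(H_2-b)=F(H_2-b)+\kappa|U|\,.
$$
Moreover, $F(H_1-b)$ and $F(H_2)$ increase by at most $\kappa|U|$, and for $u\in U$ the value $F(H_1-u)$ increases by at most $\kappa(|U|-1)$. Consequently,
$$
r^*_{H_1}(b)\geq r_{H_1}(b)\,,\qquad r^*_{H_2}(b)\leq r_{H_2}(b)\,,\qquad r^*_{H_1}(u)\geq\kappa\ \text{ for }u\in U\,.
$$
Now complete $\bar w^*$ by weights $w_{ab}\in J_b(\bar w)$ and $w_{au}\in(0,\kappa)$, $u\in U$. Then all offers to $a$ in $G_1$ are negative, while the offer of $b$ in $G_2$ is positive. Hence $y=a$. By \eqref{eq:DensityBounds},
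\begin{equation}\label{eq:CaseTwo}
\pi(\bar w^*)\geq c\,|J_b(\bar w)|\,.
\end{equation}

There are at most $2^{D^2}$ possible sets $\Phi$. For each of them, $\bar w\mapsto\bar w^*$ is a fixed translation that does not move the coordinates generating $\cG_a$. The coordinates in $\Phi$ belong to $(0,q]$ before and to $(0,q+2\kappa]$ after the translation. By \eqref{eq:DensityBounds}, the product density at $\bar w$ is thus at most $(L/f_0)^{D^2}$ times the one at $\bar w^*$. Integrating \eqref{eq:CaseTwo} and changing variables, we see that the present case contributes at most $C\,\BE[\pi(\bar w)\mid\cG_a]$ to the left-hand side of \eqref{eq:LocalGoal}. Together with \eqref{eq:CaseOne}, this proves \eqref{eq:LocalGoal}.
\end{proof}

We now sum the local inequality with exponential weights. These are built from a first-passage distance, in order to account for the vertices that are not good.

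\begin{proposition}\label{prop:Path}
There is a constant $p>1$ only depending on $D$ and $\nu$ such that, almost surely and for all $R\in\N$,
$$
\BP(\rad(\Gamma)\geq R\mid\cF_z)\leq C\ee^{-cR}\,,\qquad
\BE[|\Gamma|^p\mid\cF_z]\leq C\,,\qquad
\BE\Big[\sum_{e\in\Gamma,\,z\notin e}w_e\Bigm|\cF_z\Big]\leq C\,.
$$
\end{proposition}

\begin{proof}
We may assume that $G$ is connected. All probabilities and expectations in this proof are conditional on $\cF_z$. Let $\tau(a)$ be the minimum of $g(\gamma)$ over all paths $\gamma$ from $z$ to $a$. Then $\tau(z)\leq1$, and
\begin{equation}\label{eq:Tau}
\tau(a)\geq\tfrac12\dist(z,a)-\Xi\,,\qquad \tau(a')\leq\tau(a)+\I\{a'\text{ is good}\}\ \text{ for }a'\in N(a)\,.
\end{equation}
For $\eps\in(0,1]$ define
$$
S:=\sum_{a\in\Gamma,\ a\text{ good}}\ee^{\eps\tau(a)}\,.
$$

Let $\dist(z,a)\geq3$, so that $\cF_z\subset\cG_a$. Let $\tau_0(a)$ be the value taken by $\tau(a)$ if all edges with an endpoint in $N[a]$ are declared not to be heavy. This variable is $\cG_a$-measurable. The declaration only affects vertices within distance three of $a$, so that $|\tau_0(a)-\tau(a)|\leq(D+1)^3$. Furthermore, $\tau(a)\leq\tau(y)+1$ if $y\in N[a]$. Multiplying the inequality of Lemma \ref{lem:Local} by $\ee^{\eps\tau_0(a)}$ and taking expectations, we find that
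$$
\BE\big[\ee^{\eps\tau(a)}\I\{a\in\Gamma,\ a\text{ is good}\}\big]\leq C\,\BE\big[\ee^{\eps\tau(y)}\I\{y\in N[a]\}\big]\,.
$$
The vertex $y$ belongs to at most $D+1$ of the sets $N[a]$, and the vertices within distance two of $z$ contribute at most a constant to $S$. Summation over $a$ therefore gives
\begin{equation}\label{eq:SUpper}
\BE[S]\leq C_1\,\BE[\ee^{\eps\tau(y)}]
\end{equation}
with a constant $C_1\geq1$ that does not depend on $\eps$.

On the other hand, by \eqref{eq:Tau}, $\tau$ increases along $\Gamma$ in steps of at most one, and only on entering a good vertex. For $x\in\Gamma$, every integer $l$ with $2\leq l\leq\tau(x)$ is thus the value of $\tau$ at some good vertex of $\Gamma$. Comparing the sum over $l$ with an integral, we obtain
\begin{equation}\label{eq:SLower}
\ee^{\eps\tau(x)}\leq\ee+\eps S\,,\qquad x\in\Gamma\,.
\end{equation}
We now fix $\eps:=1/(2C_1)$. Since $S$ is bounded on a finite graph, \eqref{eq:SUpper} and \eqref{eq:SLower} with $x=y$ imply that $\BE[S]\leq2\ee C_1$.

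If $\rad(\Gamma)\geq R$ and $\Xi\leq R/4$, then $\tau(x)\geq R/4$ for some $x\in\Gamma$. Hence \eqref{eq:SLower}, Lemma \ref{lem:Peierls} and Markov's inequality yield
$$
\BP(\rad(\Gamma)\geq R)\leq2\ee^{-\lambda R/4}+C\ee^{-\eps R/4}\,,
$$
which is the first assertion.

Next, let $m_l$ be the number of good vertices of $\Gamma$ at distance $l$ from $z$. We always have $m_l\leq D^l$, and $m_l\leq\ee^{-\eps l/4}S$ if $\Xi\leq l/4$. Since $\ee^{\lambda/4}=2D$, it follows that
$$
\BE[m_l]\leq C\ee^{-\eps l/4}+2\cdot2^{-l}\qquad\text{and}\qquad\BE[m_l^p]\leq D^{l(p-1)}\,\BE[m_l]\,.
$$
For $p>1$ close enough to one, $\sum_l\BE[m_l^p]^{1/p}\leq C$. The remaining assertions now follow from Lemma \ref{lem:Peierls} and the inequalities
$$
|\Gamma|\leq2\sum_{l\geq0}m_l+2\,\Xi\,,\qquad\sum_{e\in\Gamma,\,z\notin e}w_e\leq2L\lambda|\Gamma|+\Xi'\,.\qedhere
$$
\end{proof}

To compare $G$ with a ball, we have to cut many edges at once. We do so in a random order.

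\begin{lemma}\label{lem:Cut}
Let $R\in\N$ and let $K$ be a set of at most $2D^{R+1}$ edges, none of which contains $z$ and each of which has an endpoint at distance greater than $R$ from $z$. Then
$$
\BE\big[|r_G(z)-r_{G-K}(z)|\big]\leq C\ee^{-cR}\,.
$$
\end{lemma}

\begin{proof}
Let $H$ be a subgraph containing $z$ and an edge $e\in K$, and write $\Gamma(H)$ for the path $M(H)\sd M(H-z)$. Deleting $e$ has the same effect as giving it the weight zero. Using \eqref{eq:ChangeOfr}, \eqref{eq:Assumption} and \eqref{eq:EdgeOnPath}, we get
$$
\BE\big[|r_H(z)-r_{H-e}(z)|\big]=\BE\int_{I_e}\nu((s,\infty))\,\dint s\leq L\,\BE[\nu(I_e)]=L\,\BP(e\in\Gamma(H))\,.
$$
Let $(U_e)_{e\in K}$ be independent, uniform on $[0,1]$ and independent of $w$. Let $G_s$ be obtained from $G$ by deleting all $e\in K$ with $U_e\leq s$. Adding up the changes of $r_{G_s}(z)$ at the times $U_e$, we obtain
$$
\BE\big[|r_G(z)-r_{G-K}(z)|\big]\leq L\int_0^1\sum_{e\in K}\BP(e\in\Gamma(G_s)\mid U_e>s)\,\dint s\,.
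$$
The sum is at most $|K|$. It also equals $(1-s)^{-1}$ times the expected number of edges of $K$ on $\Gamma(G_s)$. Deleting edges does not decrease distances, so this number is at most $|\Gamma(G_s)|\,\I\{\rad(\Gamma(G_s))\geq R\}$. By Proposition \ref{prop:Path}, applied to $G_s$, and H\"older's inequality, its expectation is at most $C\ee^{-cR}$. Finally,
$$
\int_0^1\min\Big\{2D^{R+1},\frac{C\ee^{-cR}}{1-s}\Big\}\,\dint s\leq CR\,\ee^{-cR}\,,
$$
and the factor $R$ is absorbed by decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Decay}]
Part (a) is contained in Proposition \ref{prop:Path}. For (b), let $e=uv$ and let $K$ be the set of edges joining a vertex at distance $R$ from $\{u,v\}$ to a vertex at distance $R+1$. Since $F$ is additive over components, $t_{G-K}(e)=t_{G[e,R]}(e)$. We apply Lemma \ref{lem:Cut} to the graph $G-e$ with $z=u$ and to the graph $G-u$ with $z=v$. In view of \eqref{eq:Threshold}, this gives
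\begin{equation}\label{eq:ThresholdDecay}
\BE\big[|t_G(e)-t_{G[e,R]}(e)|\big]\leq C\ee^{-cR}\,.
\end{equation}
The edge $e$ belongs to exactly one of the two matchings if and only if $w_e$ lies between the two thresholds. These are non-negative and independent of $w_e$, and $f\leq L$ on $(0,\infty)$. This proves (b).
\end{proof}

\begin{remark}\label{rem:Bipartite}\rm
Let $G$ be bipartite and let $W$ be the set of vertices at distance $R+1$ from $z$. The path in Lemma \ref{lem:Exchange} (b) has an odd number of edges if the deletion of a vertex lowers the removal cost, and an even number if it raises it. All paths from $z$ to $W$ have the same parity, so that $r_{G-A}(z)$ is monotone in $A\subset W$. Lemma \ref{lem:Cut} therefore yields
$$
\BE\Big[\max_{A,A'\subset W}|r_{G-A}(z)-r_{G-A'}(z)|\Big]=\BE\big[|r_G(z)-r_{G-W}(z)|\big]\leq C\ee^{-cR}\,.
$$
On bipartite graphs the boundary condition may thus depend on the weights.
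\end{remark}

\section{Proof of Theorem \ref{thm:Variance}}\label{sec:Variance}

The lower variance bound comes from edges that are so much heavier than their neighbours that they contribute additively to $F(G)$. With Section \ref{sec:CLT} in mind, we formulate this for four independent copies $w,w',\tilde w,\tilde w'$ of the weights. A \emph{recombination} is a weight vector each of whose coordinates is taken from one of these copies.

Let $\kappa$ be as in \eqref{eq:DensityBounds}. Call an edge \emph{dominant} if its four weights all exceed $2\kappa$, while the four weights of every adjacent edge are all less than $\kappa$. Let $\cD$ be the set of dominant edges, and let $\cH$ be the $\sigma$-field generated by $\cD$ and by all weights of the edges outside $\cD$. We write $\nu_\kappa$ for the law $\nu$ conditioned on $(2\kappa,\infty)$.

\begin{lemma}\label{lem:Dominant}
\begin{itemize}
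\item[\rm(a)] For every recombination $\hat w$, the variable $F(\hat w)-\sum_{e\in\cD}\hat w_e$ is $\cH$-measurable.
\item[\rm(b)] Given $\cH$, the $4|\cD|$ weights of the dominant edges are independent with law $\nu_\kappa$.
\item[\rm(c)] We have $\BE[|\cD|]\geq cn$ and $\BP(|\cD|<cn)\leq\ee^{-cn}$.
\end{itemize}
\end{lemma}

\begin{proof}
A matching that misses a dominant edge is improved by inserting this edge and removing at most two others. So the optimal matching contains $\cD$, and the variable in (a) is the maximum weight of a matching in the graph obtained by deleting the endpoints of the dominant edges.

For (b), let $A$ be a matching. An edge with weights less than $\kappa$ is not dominant. Therefore $\{\cD=A\}$ is the intersection of the event that all weights on $A$ exceed $2\kappa$ with an event that only involves edges outside $A$.

Finally, each edge is dominant with probability at least $\nu((2\kappa,\infty))^4\,\nu((0,\kappa))^{8D}>0$. A greedy choice provides at least $cn$ edges for which these events involve disjoint sets of weights. Now (c) follows from the Chernoff bound.
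\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Variance}]
The upper bound in \eqref{eq:VarianceOrder} follows from Proposition \ref{prop:Covariance} and \eqref{eq:FirstOrder}. By Lemma \ref{lem:Dominant},
$$
\BV[F(w)]\geq\BE\big[\BV[F(w)\mid\cH]\big]=\BV[\nu_\kappa]\,\BE[|\cD|]\geq cn\,.
$$

To identify the limits, let $(U_j)_{j\in E}$ be independent uniform variables on $[0,1]$, independent of the weights, and put $A_j:=\{k\in E:U_k<U_j\}$. For a subgraph $H$ containing the edge $j$, write $F_H(w)$ for $F(H)$ as a function of the weights, and define
$$
\alpha_j(H):=\BE\big[w_j\I\{j\in M(H)\}\big]\,,\qquad
\beta_j(H):=\frac12\,\BE\big[\Delta_jF_H(w)\,\Delta_jF_H(w^{A_j})\big]\,.
$$
Proposition \ref{prop:Covariance} holds for every enumeration of the edges, in particular for the one induced by the $U_j$. Hence
$$
\BE[F(G)]=\sum_{j\in E}\alpha_j(G)\qquad\text{and}\qquad\BV[F(G)]=\sum_{j\in E}\beta_j(G)\,.
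$$
Theorem \ref{thm:Decay} (b) and the Cauchy--Schwarz inequality show that
$$
|\alpha_j(G)-\alpha_j(G[j,R])|\leq C\ee^{-cR}\,.
$$
By \eqref{eq:EdgeFormula}, each of the two factors in $\beta_j(H)$ has the form $(w_j-t)^+-(w_j'-t)^+$, where $t$ is the threshold of $j$ for a vector of independent weights with law $\nu$. This expression is $1$-Lipschitz in $t$ and bounded by $d_j$, and the thresholds are independent of $d_j$. Thus \eqref{eq:ThresholdDecay} gives
$$
|\beta_j(G)-\beta_j(G[j,R])|\leq C\ee^{-cR}\,.
$$

Distribute the terms $\alpha_j(G[j,R])$ and $\beta_j(G[j,R])$ equally to the two endpoints of $j$. Up to an error of at most $C\ee^{-cR}$, both $\BE[F(G)]/|V|$ and $\BV[F(G)]/|V|$ then become averages over $v\in V$ of fixed functions of the rooted ball of radius $R+1$ around $v$. There are finitely many such balls, so these averages converge along a locally convergent sequence. Letting $R\to\infty$ shows that the two limits exist and only depend on $\nu$ and the local limit. The claim about positivity follows from \eqref{eq:VarianceOrder}.
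\end{proof}

\section{Proof of Theorem \ref{thm:CLT}}\label{sec:CLT}

We keep the four copies of the weights. We regard $\omega=(w,w')$ as a vector of $n$ independent pairs, with independent copy $(\tilde w,\tilde w')$. Accordingly, $\omega^A$ is obtained by replacing $(w_k,w_k')$ with $(\tilde w_k,\tilde w_k')$ for $k\in A$, while $w^A$ and $\Delta_jF$ still refer to the pair $w,w'$. Put
$$
T_j(\omega):=\Delta_jF(w)\,\Delta_jF(w^{[j-1]})\,,\qquad T:=\frac12\sum_{j=1}^nT_j(\omega)\,.
$$
By Proposition \ref{prop:Covariance}, $\BE[T]=\sigma^2:=\BV[F(w)]$. Further, let
$$
Z_{kj}:=T_j(\omega^{[k-1]})-T_j(\omega^{[k]})\,,
$$
and let $X_k$ be $F(w)$ minus the value of $F$ after $w_k$ has been replaced with $\tilde w_k$. The first lemma turns Proposition \ref{prop:Path} into a bound on the second-order differences.

\begin{lemma}\label{lem:SecondOrder}
For every $k\in E$,
$$
\sum_{j=1}^n\BE\big[|X_k|\,|Z_{kj}|\big]\leq C\,.
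$$
\end{lemma}

\begin{proof}
Let $z$ be an endpoint of $k$. We regard $r_G(z)$ as a function of the weights and define
$$
\mu_j(x):=\BE\big[d_j\,|\Delta_jr_G(z)|\bigm|w_k=x\big]\,,\qquad j\neq k\,.
$$
If $z\in j$, then $\Delta_jr_G(z)=\Delta_jF(w)$, and $\mu_j(x)\leq C$ by \eqref{eq:FirstOrder}. There are at most $D$ such edges. If $z\notin j$, we use \eqref{eq:ChangeOfr} and integrate first over $w_j$ and $w_j'$, on which $I_j$ does not depend. This gives
$$
\mu_j(x)=\BE\Big[\int_{I_j}\psi(s)\,\dint s\Bigm|w_k=x\Big]\quad\text{with}\quad\psi(s):=2\,\BE\big[d_j\,\I\{w_j'<s<w_j\}\big]\,.
$$
For $s>0$, assumption \eqref{eq:Assumption} implies that
$$
\psi(s)\leq2\,\BE[w_j\I\{w_j>s\}]=2s\,\nu((s,\infty))+2\int_s^\infty\nu((u,\infty))\,\dint u\leq2L^2(1+s)f(s)\,.
$$
By \eqref{eq:EdgeOnPath} we get $\mu_j(x)\leq2L^2\,\BE[(1+w_j)\I\{j\in\Gamma\}\mid w_k=x]$. Since $w_k$ is $\cF_z$-measurable, Proposition \ref{prop:Path} shows that
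\begin{equation}\label{eq:SumMu}
\sum_{j\neq k}\mu_j(x)\leq C\qquad\text{for $\nu$-almost all }x\,.
\end{equation}

Let $\cK$ be the $\sigma$-field generated by the four weights of $k$, and let $j\neq k$. The vectors $\omega^{[k-1]}$ and $\omega^{[k]}$ differ only in their $k$th pair. Their other pairs are independent of $\cK$ and distributed as in $\omega$. Both factors of $T_j$ are bounded by the variable $d_j$ formed from the common $j$th pair. Hence $|Z_{kj}|$ is at most this variable times the sum of the absolute changes of the two factors. Each of these changes is the effect on $\Delta_jF$ of altering the weight of $k$. As $F(G-z)$ does not depend on this weight, it is also the effect on $\Delta_jr_G(z)$. It follows that
$$
\BE[|Z_{kj}|\mid\cK]\leq2\big(\mu_j(w_k)+\mu_j(w_k')+\mu_j(\tilde w_k)+\mu_j(\tilde w_k')\big)\,.
$$
Now $|X_k|\leq w_k^++\tilde w_k^+$, and this bound is $\cK$-measurable. So \eqref{eq:SumMu} controls the sum over $j\neq k$. The term $j=k$ is bounded by \eqref{eq:FirstOrder} and \eqref{eq:ExpMoment}.
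\end{proof}

Let $\varphi(t):=\BE[\ee^{\ii tY}]$ be the characteristic function of $Y:=F(w)-\BE[F(w)]$. We show that it almost solves the Gaussian differential equation. The dominant edges provide the decay of the error term.

\begin{lemma}\label{lem:ODE}
There is a constant $t_0\in(0,1]$ only depending on $D$ and $\nu$ such that
$$
|\varphi'(t)+\sigma^2t\,\varphi(t)|\leq C\,nt^2\,\ee^{-cnt^2}\,,\qquad|t|\leq t_0\,.
$$
\end{lemma}

\begin{proof}
We have $\Delta_j\ee^{\ii tY}=\ee^{\ii tY}(1-\ee^{-\ii t\Delta_jF(w)})$. Applying Proposition \ref{prop:Covariance} to $\varphi'(t)=\ii\Cov(\ee^{\ii tY},F(w))$, we obtain
$$
\varphi'(t)=-t\,\BE[\ee^{\ii tY}T]+\frac\ii2\sum_{j=1}^n\BE[\ee^{\ii tY}Q_j]\,,
$$
where
$$
Q_j:=\big(1-\ee^{-\ii t\Delta_jF(w)}-\ii t\Delta_jF(w)\big)\,\Delta_jF(w^{[j-1]})\,.
$$
Next we apply Proposition \ref{prop:Covariance} to the vector of pairs $\omega$. This yields
$$
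\BE[\ee^{\ii tY}T]-\sigma^2\varphi(t)=\Cov(\ee^{\ii tY},T)=\frac14\sum_{k,j=1}^n\BE[\ee^{\ii tY}Q_{kj}]
$$
with $Q_{kj}:=(1-\ee^{-\ii tX_k})Z_{kj}$. Altogether,
\begin{equation}\label{eq:ODE}
|\varphi'(t)+\sigma^2t\,\varphi(t)|\leq\sum_{j=1}^n\big|\BE[\ee^{\ii tY}Q_j]\big|+|t|\sum_{k,j=1}^n\big|\BE[\ee^{\ii tY}Q_{kj}]\big|\,.
\end{equation}

Let $Q$ be one of $Q_j$ and $Q_{kj}$. It is a function of differences $F(\hat w)-F(\check w)$, where $\hat w$ and $\check w$ are recombinations that differ only in the coordinate $j$ or only in the coordinate $k$. By Lemma \ref{lem:Dominant} (a), $Q$ is measurable with respect to the $\sigma$-field $\cH'$ generated by $\cH$ and the weights of $j$ and $k$. By parts (a) and (b) of the same lemma,
$$
\big|\BE[\ee^{\ii tY}\mid\cH']\big|\leq|\chi(t)|^{(|\cD|-2)^+}\,,
$$
where $\chi$ is the characteristic function of $\nu_\kappa$. This law has a positive and finite variance, so there is $t_0\in(0,1]$ such that $|\chi(t)|\leq\ee^{-ct^2}$ for $|t|\leq t_0$. For such $t$, Lemma \ref{lem:Dominant} (c) and the Cauchy--Schwarz inequality give
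\begin{equation}\label{eq:Damping}
\big|\BE[\ee^{\ii tY}Q]\big|\leq C\ee^{-cnt^2}\,\BE[|Q|]+\ee^{-cn}\,\BE[|Q|^2]^{1/2}\,.
\end{equation}

We have $|Q_j|\leq t^2d_j^3/2$ and $|Q_{kj}|\leq|t|\,|X_k|\,|Z_{kj}|$. By \eqref{eq:FirstOrder} and \eqref{eq:ExpMoment}, $\BE[|Q_j|^2]^{1/2}\leq Ct^2$ and $\BE[|Q_{kj}|^2]^{1/2}\leq C|t|$. By Lemma \ref{lem:SecondOrder}, $\sum_{k,j}\BE[|Q_{kj}|]\leq Cn|t|$. Inserting these bounds into \eqref{eq:Damping}, we see that the right-hand side of \eqref{eq:ODE} is at most
$$
Cnt^2\ee^{-cnt^2}+Cn^2t^2\ee^{-cn}\,.
$$
Since $|t|\leq1$, the second term is absorbed by the first after decreasing $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CLT}]
By Theorem \ref{thm:Variance} we may assume that the constant $c$ in Lemma \ref{lem:ODE} satisfies $cn\leq\sigma^2/2$. Integrating the derivative of $\varphi(t)\ee^{\sigma^2t^2/2}$, we find for $|t|\leq t_0$ that
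$$
\big|\varphi(t)-\ee^{-\sigma^2t^2/2}\big|\leq Cn\int_0^{|t|}s^2\,\ee^{-cns^2-\sigma^2(t^2-s^2)/2}\,\dint s\leq Cn|t|^3\ee^{-cnt^2}\,.
$$
Esseen's smoothing inequality \cite[Section XVI.3]{Feller} states that
$$
\sup_{s\in\R}|\BP(Y\leq\sigma s)-\BP(Z\leq s)|\leq\frac1\pi\int_{-t_0}^{t_0}\frac{|\varphi(t)-\ee^{-\sigma^2t^2/2}|}{|t|}\,\dint t+\frac4{\sigma t_0}\,.
$$
The integral is at most $Cn\int_\R t^2\ee^{-cnt^2}\,\dint t\leq Cn^{-1/2}$, and $\sigma\geq cn^{1/2}$ by Theorem \ref{thm:Variance}. This completes the proof.
\end{proof}

\end{document}
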